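\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\allowdisplaybreaks
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\tow}{\rightharpoonup}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\io}{\int_\Omega}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\title[Navier--Stokes-like problems for every $r>1$]{Weak solutions to Navier--Stokes-like problems with dynamic slip for every exponent $r>1$}
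\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study three-dimensional incompressible flows in a bounded Lipschitz domain, with the stress given by a maximal monotone $r$-graph and with dynamic slip on the wall. Weak solutions for arbitrary data were known to exist for $r>6/5$. We construct them for every $r>1$. For $r<6/5$ they satisfy the energy inequality at all times and the energy equality at almost all times. For $r=6/5$ they are continuous in the energy space and satisfy the energy inequality up to an arbitrarily small error. The no-slip condition is covered as well.
\end{abstract}

\maketitle

\section{Introduction}

The motion of an incompressible fluid is governed by the balance of linear momentum and by two constitutive relations, one in the bulk and one on the wall. For polymer melts the second relation may involve the acceleration of the fluid, an effect known as dynamic slip. Abbatiello, Bul\'i\v cek and Maringov\'a \cite{ABM} found the function spaces suited to this condition. They proved that weak solutions exist for all data, provided that the growth exponent $r$ of the dissipation exceeds $6/5$. The same restriction appears throughout the theory of non-Newtonian fluids, because for $r\le 6/5$ the energy estimate gives no compactness of the convective term. The purpose of this paper is to remove it.

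\subsection*{Problem formulation}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain with outer normal $n$, and put $Q=(0,T)\times\Omega$, $\Gamma=(0,T)\times\partial\Omega$. Given $\alpha,\beta>0$, a force $f$ and an initial velocity $v_0$, we seek a velocity $v$, stresses $S$, $\sigma$ and a pressure $p$ such that
\begin{subequations}\label{problem}
\begin{align}
\diver v=0,\qquad \pt v+\diver(v\otimes v)-\diver S+\nabla p&=f&&\text{in }Q,\\
v\cdot n=0,\qquad -(Sn)_\tau&=\alpha\sigma+\beta\pt v&&\text{on }\Gamma,\\
v(0)&=v_0&&\text{in }\overline\Omega,\\
(S,Dv)\in\A\ \text{ in }Q,\qquad(\sigma,v)&\in\B&&\text{on }\Gamma.
\end{align}
\end{subequations}
Here $Dv$ is the symmetric gradient, the index $\tau$ marks the tangential part, $\A$ is a maximal monotone $r$-graph and $\B$ is a maximal monotone $2$-graph. The graphs may be multivalued and need not have potentials. The power law $S=|Dv|^{r-2}Dv$ is the basic example.

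\subsection*{The role of parameter $r$}
Monotone operator theory gives weak solutions for $r\ge11/5$, as shown by Ladyzhenskaya \cite{Lady}. Lipschitz truncation lowers the bound to $r>6/5$; see \cite{DRW} for explicit laws, \cite{BGMS} for graphs and \cite{BDS} for the solenoidal truncation. For problem \eqref{problem}, Theorem~5.2 of \cite{ABM} provides a weak solution with the energy inequality if $r>6/5$, and with the energy equality if $r\ge11/5$.

Two kinds of results are available for $r\le6/5$. Abbatiello and Feireisl \cite{AF} constructed generalized solutions, for which the momentum equation contains an additional measure-valued stress. Burczak, Modena and Sz\'ekelyhidi \cite{BMS} applied convex integration to the power law on the torus. For $r<6/5$ they obtained solutions with the energy inequality, whose initial data are produced by the construction. They also obtained distributional solutions for every datum in $L^2$. These violate the energy inequality, attain the datum only weakly in $L^2$, and have gradients only in $L^q$ with $q<6/5$, which misses the energy class when $r=6/5$. To our knowledge, no solution with the energy inequality was known for general data and $r<6/5$, under any boundary condition.

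The closest result concerns the inviscid case. Demmel and Wiedemann \cite{DW} recently proved that the Euler equations on the torus have an energy-admissible weak solution for every datum in $L^2$. They observe that a loss of energy in a weak limit creates the room needed for convex integration. They exploit it by taking a convex combination with a restarted solution and by mollifying on a time-dependent scale. Our proof rests on the same principle, but their two operations are unavailable here. The nonlinear relation $\A$ is not preserved by convex combinations, and mollification breaks down at the wall, as they point out.

\subsection*{Result}
The precise form of the following statement is Theorem~\ref{main}.

\begin{theorem*}
For all $r>1$ and all data of finite energy, problem \eqref{problem} has a global weak solution. If $r\ne6/5$, it satisfies the energy inequality, and if $r<6/5$, it satisfies the energy equality at almost every time. If $r=6/5$, the energy inequality holds up to any prescribed error $\e>0$.
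\end{theorem*}

We do not know whether the error at $r=6/5$ can be removed. At this exponent our perturbations dissipate energy at a rate which is large compared with their own kinetic energy.

Sections~\ref{spaces} and~\ref{graphs} contain the function spaces and the monotone problems. In Section~\ref{flow} we build approximations whose error is a uniformly small integrable stress. Their limit is a solution until energy is first lost. From that time on we mix and glue the approximations into a subsolution with a strictly positive reserve of energy, and we turn this subsolution into a solution by convex integration. Appendix~\ref{app} identifies the graph when the convective term converges only in $L^1$.

Besides the principle of \cite{DW}, we borrow subsolutions and their generalized energy from \cite{DS}, and the jets with a temporal corrector from \cite{BV,BCV,BMS}. The use of one moving block at a time comes from \cite{BCK}. The lemma in the appendix is a parabolic relative of the div-curl lemma in \cite{CDM}.

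\subsection*{Notation}
We write $r'=r/(r-1)$ and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. All stresses are symmetric. The constants $c,C$ depend only on the data, unless stated otherwise. Subsequences are not relabelled. Results stated on $(0,T)$ are also used on subintervals. Except in Definitions~\ref{graph}, \ref{weak} and Theorem~\ref{main}, we assume $1<r\le6/5$.

\section{Function spaces}\label{spaces}

\subsection*{Gelfand triplet}
Let $\V$ consist of the Lipschitz fields $\varphi$ on $\overline\Omega$ with $\diver\varphi=0$ in $\Omega$ and $\varphi\cdot n=0$ on $\partial\Omega$. As in \cite{ABM}, we identify $\varphi$ with the pair $(\varphi,\varphi|_{\partial\Omega})$. The space $H$ is the closure of $\V$ in $L^2(\Omega)\times L^2(\partial\Omega)$, with
\[
(u,v)=\io u\cdot v+\beta\int_{\partial\Omega}u\cdot v,\qquad \|v\|^2=(v,v).
\]
For $1<q<\infty$, the space $V_q$ is the closure of $\V$ in the norm $\|v\|_{W^{1,q}}+\|v\|$. By Korn's inequality this norm is equivalent to $\|Dv\|_q+\|v\|$. The embeddings $V_q\hookrightarrow H\hookrightarrow V_q^*$ are dense, and $V_2\hookrightarrow H$ is compact. We set
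\[
X=L^r(0,T;V_r),\qquad \W=\{z\in X:\pt z\in X^*\}.
\]
Then $\W\subset C([0,T];H)$, and $\frac{d}{dt}\frac12\|z\|^2=\la\pt z,z\ra$ for $z\in\W$. By the Aubin--Lions lemma, bounded subsets of $\W$ are precompact in $L^1(Q)$.

For a tensor $U\in L^1(\Omega)$, we denote by $\diver U$ the functional $\varphi\mapsto-\io U:D\varphi$ on $\V$. Thus $\diver(p\,\Id)=0$. Evolution equations are tested with $\varphi\in\V$ and hold in the sense of distributions in time. For $h\in H$, the Riesz theorem gives a unique $Kh\in V_2$ with
\begin{equation}\label{K}
h=Kh-\diver DKh,
\end{equation}
and we put $|h|_*=\|Kh\|_{V_2}$. This norm metrizes weak convergence on bounded subsets of $H$. Consequently, if $v^n$ is bounded in $L^\infty(0,T;H)$ and the functions $(v^n(\cdot),\varphi)$ are equicontinuous for each $\varphi\in\V$, then a subsequence converges in $|\cdot|_*$, uniformly in time.

\subsection*{Generalized energy}
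For tensors $R,U\in L^1(\Omega)$ and $v\in H$, let
\[
[R]=\frac12\io\big(\tr R-3\lambda_{\min}(R)\big),\qquad \E(v,U)=\frac12\|v\|^2+[U-v\otimes v].
\]
The functional $[R]$ is sublinear and comparable to the $L^1$-norm of the trace-free part of $R$. The functional $\E$ is Lipschitz on bounded subsets of $H\times L^1(\Omega)$. It is also convex, because
\[
\E(v,U)=\frac\beta2\int_{\partial\Omega}|v|^2+\frac12\io\Big(\tr U+3\max_{|\xi|=1}\big((v\cdot\xi)^2-\xi\cdot U\xi\big)\Big).
\]

\section{Maximal monotone graphs}\label{graphs}

\begin{definition}\label{graph}
A set $\A$ of pairs of symmetric matrices is a maximal monotone $r$-graph if it is maximal monotone, contains $(0,0)$, and there are $C_1,C_2>0$ such that
\[
S:D\ge C_1(|S|^{r'}+|D|^r)-C_2\qquad\text{for all }(S,D)\in\A.
\]
A maximal monotone $2$-graph $\B\subset\R^3\times\R^3$ is defined in the same way with $r=2$.
\end{definition}

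It follows that $|S|\le C(1+|D|^{r-1})$ on $\A$ and $|\sigma|\le C(1+|v|)$ on $\B$. We use two standard facts \cite[Lemmata~4.3 and~4.4]{ABM}, which hold for $\B$ too. First, for every $D\in L^r$ there is $S\in L^{r'}$ with $(S,D)\in\A$ almost everywhere. Second, let $(S^n,D^n)\in\A$ converge weakly to $(S,D)$ in $L^{r'}\times L^r$, and let $\limsup\int S^n:D^n\le\int S:D$. Then $(S,D)\in\A$ almost everywhere (Minty's lemma). By the first fact and monotonicity, $\liminf\int S^n:D^n\ge\int S:D$ always holds. Both statements remain valid with a bounded positive weight in the integrals.

Fix $f\in X^*$. We write $A\in\M(v)$ if
\[
\la A,\varphi\ra=\io S:D\varphi+\alpha\int_{\partial\Omega}\sigma\cdot\varphi-\la f,\varphi\ra
\]
for some $S,\sigma$ with $(S,Dv)\in\A$ and $(\sigma,v)\in\B$ almost everywhere. The relation $\M$ is monotone at almost every time, and
\begin{equation}\label{coer}
\begin{aligned}
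\|A\|_{V_r^*}&\le C\big(1+\|v\|_{V_r}^{r-1}+\|v\|+\|f\|_{V_r^*}\big),\\
\la A,v\ra&\ge c\|v\|_{V_r}^r-C\big(1+\|v\|^2+\|f\|_{V_r^*}^{r'}\big).
\end{aligned}
\end{equation}
Suppose that $v^n$ is bounded in $L^\infty(0,T;H)$, $v^n\tow v$ in $X$, $A^n\in\M(v^n)$ and $A^n\tow A$ in $X^*$. The facts above give
\begin{equation}\label{lsc}
\liminf_{n\to\infty}\int_s^t\la A^n,v^n\ra\ge\int_s^t\la A,v\ra\qquad(0\le s<t\le T),
\end{equation}
and $A\in\M(v)$ whenever $\int_0^T\la A^n,v^n\ra\to\int_0^T\la A,v\ra$.

\begin{lemma}\label{mono}
Let $a\in X\cap L^\infty(0,T;H)$, $G\in X^*$ and $z_0\in H$. There are $z\in\W$ and $A\in\M(a+z)$ with
\[
\pt z+A=G,\qquad z(0)=z_0.
\]
The quantity $\sup_t\|z\|+\|z\|_X+\|A\|_{X^*}$ is bounded in terms of the norms of $a,G,z_0$. If $G$ is replaced by $G-F$ and $(F,z)\ge0$ for almost every $t$, the same bound holds, and it controls $\int_0^T(F,z)$ as well. If two right-hand sides differ by $F\in L^1(0,T;H)$, the corresponding functions $z$ differ by at most $\int_0^T\|F\|$ in $C([0,T];H)$.
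\end{lemma}

\begin{proof}
The bounds follow by testing with $z$ and using \eqref{coer} and Gronwall's lemma. The last claim follows from monotonicity.

Existence is classical. Let first $z_0=0$ and substitute $z=e^t\zeta$. On $X\cap L^2(0,T;H)$, the operator $\zeta\mapsto\zeta+e^{-t}\M(a+e^t\zeta)$ is monotone, bounded and coercive. Its values are nonempty and convex, and its graph is strongly-weakly closed, so it is maximal monotone. Its sum with the maximal monotone operator $\pt$, taken with zero initial value, is therefore onto \cite[Chapter~32]{Z}. The solution is continuous in $H$, hence $A\in X^*$ by \eqref{coer}. A datum $z_0\in\V$ can be absorbed into $a$. A general datum is reached by approximation, using contractivity in $H$ and Minty's lemma.
\end{proof}

The next lemma restores the constitutive relations after a concentrated perturbation of the velocity. It needs no continuity of the graphs.

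\begin{lemma}\label{corr}
Let $v\in X\cap L^\infty(0,T;H)$, $A\in\M(v)$ and $s\in(0,T)$. Let $w_j\in C_c^\infty((s,T)\times\Omega)$ be solenoidal and bounded in $X\cap L^\infty(0,T;H)$, with
\[
\sup_t\|\nabla w_j\|_1\to0,\qquad \omega:=\limsup_{j\to\infty}\|Dw_j\|_{L^r(Q)}\le1.
\]
Let $k_j$ vanish for $t<s$ and tend to zero, either strongly in $X^*$ or weakly$^*$ in $L^\infty(Q)$. Then there are $z_j\in\W$, tensors $N_j\in L^\infty(Q)$ and $A_j\in\M(v_j)$, where $v_j=v+w_j+z_j$, such that $z_j$, $N_j$ and $A_j-A$ vanish for $t<s$, and
\begin{gather}
\pt z_j+A_j-A+\diver N_j=k_j,\label{correq}\\
\sup_t\big(\|z_j\|+\|N_j\|_1\big)\to0,\qquad A_j\tow A\ \text{ in }X^*,\notag\\
\limsup_{j\to\infty}\,\sup_t\Big|\int_0^t\la A_j,v_j\ra-\la A,v\ra\Big|\le C_v\,\omega^{r-1}.\label{corrd}
\end{gather}
The constant $C_v$ depends only on the data and on a bound for $v$ in $X\cap L^\infty(0,T;H)$.
\end{lemma}

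\begin{proof}
Let $(S,\sigma)$ represent $A$, and put $B_j=\{|Dw_j|>1+|Dv|\}$. Choose $N_j$, equal to zero outside $B_j$, so that $(S+N_j,Dv+1_{B_j}Dw_j)\in\A$. Then
\[
|N_j|\le C1_{B_j}|Dw_j|^{r-1}\le C|Dw_j|,
\]
which gives the claims about $N_j$. By dominated convergence, $d_j:=(1-1_{B_j})Dw_j\to0$ in $L^r(Q)$.

Put $\tilde A_j=A-\diver N_j$. Solve \eqref{correq} on $(s,T)$ with $z_j(s)=0$ by Lemma~\ref{mono}, and let $(S_j,\sigma_j)$ represent $A_j$. The sequence $z_j$ is bounded in $\W$, hence precompact in $L^1(Q)$. Therefore
\[
\frac12\|z_j(t)\|^2+\int_0^t\la A_j-\tilde A_j,z_j\ra=\int_0^t\la k_j,z_j\ra\to0\qquad\text{uniformly in }t.
\]
By monotonicity, $\la A_j-\tilde A_j,z_j\ra\ge-\io(S_j-S-N_j):d_j$. Hence both terms on the left tend to zero uniformly. It follows that $z_j,w_j\tow0$ in $X$ and, by \eqref{correq}, that $A_j\tow A$ in $X^*$. Now write
\begin{align*}
\la A_j,v_j\ra-\la A,v\ra={}&\la A_j-A,v\ra+\la A,z_j\ra+\la A_j-\tilde A_j,z_j\ra-\la f,w_j\ra\\
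&+\io(S_j:Dw_j+N_j:Dz_j).
\end{align*}
The integrals over $(0,t)$ of the first four terms tend to zero uniformly in $t$. The integral of the last term is at most $C_v\,\omega^{r-1}(1+\|Dv_j\|_{L^r(Q)})+o(1)$ in modulus. Taking $t=T$ and using the coercivity of $\A$, we get $\limsup\|Dv_j\|_{L^r(Q)}\le C_v$. This proves \eqref{corrd}.
\end{proof}

We shall twice use the following algebraic identity, valid for $\lambda+\mu=1$:
\begin{equation}\label{mix}
\la\lambda\hat A-A,\,v-\lambda\hat v\ra=\mu\big(\lambda\la\hat A,\hat v\ra-\la A,v\ra\big)-\lambda\la A-\hat A,\,v-\hat v\ra.
\end{equation}

\section{Navier--Stokes-like flow}\label{flow}

\begin{definition}\label{weak}
Let $T,\alpha,\beta>0$ and $r\in(1,\infty)$. Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, $f\in L^{r'}(0,T;V_r^*)$ and $v_0\in H$. Let $\A$ be a maximal monotone $r$-graph and $\B$ a maximal monotone $2$-graph. A weak solution to \eqref{problem} is a triplet
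\[
v\in L^r(0,T;V_r)\cap C_w([0,T];H),\qquad S\in L^{r'}(Q),\qquad\sigma\in L^\infty(0,T;L^2(\partial\Omega))
\]
such that $(S,Dv)\in\A$ and $(\sigma,v)\in\B$ almost everywhere, $\|v(t)-v_0\|\to0$ as $t\to0_+$, and
\[
\frac d{dt}(v,\varphi)+\io(S-v\otimes v):D\varphi+\alpha\int_{\partial\Omega}\sigma\cdot\varphi=\la f,\varphi\ra\qquad\text{for all }\varphi\in\V.
\]
It satisfies the energy inequality with error $\e\ge0$ if, for all $t\in(0,T)$,
\begin{equation}\label{energy}
\frac12\|v(t)\|^2+\int_0^t\io S:Dv+\alpha\int_0^t\int_{\partial\Omega}\sigma\cdot v\le\frac12\|v_0\|^2+\int_0^t\la f,v\ra+\e.
\end{equation}
\end{definition}

This is the notion of \cite[Definition~5.1]{ABM}, written with Lipschitz test functions, since for $r\le6/5$ the tensor $v\otimes v$ is merely integrable.

\begin{theorem}\label{main}
Let the data be as in Definition~\ref{weak}.
\begin{enumerate}
\item[(i)] If $r\ne6/5$, there is a weak solution satisfying \eqref{energy} with $\e=0$. If $r<6/5$, it can be chosen so that equality holds in \eqref{energy} for almost every $t$.
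\item[(ii)] If $r=6/5$, then for every $\e>0$ there is a weak solution with $v\in C([0,T];H)$ which satisfies \eqref{energy}.
\end{enumerate}
\end{theorem}

The case $r>6/5$ is \cite[Theorem~5.2]{ABM}, so we return to $1<r\le6/5$.

\begin{remark}
The proof uses only that $\V$ is a linear space of Lipschitz solenoidal tangential fields which contains all smooth compactly supported ones. Taking $\V$ to be the space of the latter, we obtain the same result for $r\le6/5$ with the no-slip condition.
\end{remark}

\begin{definition}
A subsolution with datum $v_0$ is a triplet $(v,A,R)$ with $v\in X\cap C_w([0,T];H)$, $v(0)=v_0$, $A\in\M(v)$, $R\in L^\infty(0,T;L^1(\Omega))$ and
\[
\pt v+A+\diver(v\otimes v+R)=0.
\]
We also require, for every $s>0$, that $v\in C([s,T];H)$ and that $\{R(t)\}_{t>s}$ is equi-integrable. Its gap with respect to an energy level $E$ is
\[
g(t)=E-\frac12\|v(t)\|^2-\int_0^t\la A,v\ra.
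\]
The subsolution is strict if $g-[R]$ has a positive essential infimum on $(s,T)$ for every $s>0$.
\end{definition}

For $E=\frac12\|v_0\|^2$, inequality \eqref{energy} reads $g\ge-\e$. By \eqref{coer}, a lower bound on $g$ gives bounds on $v$ in $X\cap L^\infty(0,T;H)$ and on $A$ in $X^*$.

\subsection{Existence for the $\e$-approximating problem}

We replace the convective term by a force in $H$ which differs from it by a small integrable stress and does not produce energy.

\begin{lemma}\label{select}
Let $M\ge1$, $\eta\in(0,1)$ and $\bar z\in H$ with $\|\bar z\|\le M$. There is $U\in L^1(\Omega)$ such that $\|U-\bar z\otimes\bar z\|_1\le CM\eta$, the functional $\diver U$ is represented by some $F\in H$, and
\[
(F,z)\ge\eta\|F\|\qquad\text{whenever }\|z-\bar z\|\le\eta.
\]
\end{lemma}

\begin{proof}
Let $B\subset H$ be the closed ball with centre $\bar z$ and radius $2\eta$. For $q\ge4$, let $y_q$ minimize $|\Omega|^{-1/q}\|Dy\|_q$ over $V_q\cap B$, and let $l_q$ be the minimum. Since $B$ meets $\V$, the numbers $l_q$ increase to a finite limit $l$. A weak limit point $y\in V_4\cap B$ of $y_q$ satisfies $\|Dy\|_\infty\le l$.

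We have $2(Dy)y=(y\cdot\nabla)y+\frac12\nabla|y|^2$ and $\io(Dy)y\cdot y=0$. Hence, for $\varphi\in\V\cap B$,
\[
\la\diver(y\otimes y),\varphi\ra=2\io(Dy)y\cdot(\varphi-y)\ge-24\,lM\eta.
\]
If $l=0$, put $U=y\otimes y$. Otherwise fix $q$ with $l_q\ge l/2$, and put
\[
\Lambda=\frac{|Dy_q|^{q-2}Dy_q}{|\Omega|\,l_q^{q-1}},\qquad U=y\otimes y-48M\eta\,\Lambda.
\]
Then $\|\Lambda\|_1\le1$, and the minimality of $y_q$ gives $\io\Lambda:D\varphi\ge l_q$ for $\varphi\in\V\cap B$.

In both cases $U$ satisfies the required bound, and $\diver U\ge0$ on $\V\cap B$. As $\V$ is dense in $H$, the functional $\diver U$ is bounded in the norm of $H$, and its representative $F$ is nonnegative on $B$. If $F\ne0$, we evaluate it at $z-\eta F/\|F\|\in B$.
\end{proof}

\begin{proposition}\label{approx}
Let $a,G,z_0$ be as in Lemma~\ref{mono}, let $\kappa\in C([0,T];[1,2])$ and $\e>0$. There are $z\in\W$, $A\in\M(a+z)$ and a step function $U:[0,T]\to L^1(\Omega)$ with $\diver U(t)\in H$, such that $z(0)=z_0$ and
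\[
\pt z+A+\kappa\diver U=G,\qquad(\diver U,z)\ge0,\qquad\|U-z\otimes z\|_1\le\e.
\]
The bounds of Lemma~\ref{mono} hold independently of $\e$.
\end{proposition}

\begin{proof}
Let $M\ge1$ be the bound for $\|z\|$ from Lemma~\ref{mono}, and let $\eta$ be small compared with $\e/M$. Start at $s_0=0$. At time $s_k$, choose $U$ and $F=\diver U$ by Lemma~\ref{select} with $\bar z=z(s_k)$. Keep them fixed and solve the equation until the first time $s_{k+1}$ at which $\|z-\bar z\|=\eta$, or until $T$. Since $(F,z)\ge\eta\|F\|$, the bound $M$ persists, and $\eta\int_0^{s_k}\|F\|\le C$ for all $k$.

Suppose that there are infinitely many steps. By the last claim of Lemma~\ref{mono}, the solutions on $[0,T]$ with right-hand sides $G-\kappa F1_{(0,s_k)}$ form a Cauchy sequence in $C([0,T];H)$. Their limit is continuous and equals $z$ on each $[0,s_k]$. This contradicts $\|z(s_{k+1})-z(s_k)\|=\eta$.
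\end{proof}

\subsection{Gluing of approximations}

A sequence of approximations with a common reserve of energy can be glued into one strict subsolution. More accurate approximations are used closer to the initial time.

\begin{proposition}\label{glue}
Let $m:(0,T]\to(0,1]$ be nondecreasing. Let $v^n$, $A^n$, $U^n$, $h^n$ be bounded in $X\cap C([0,T];H)$, $X^*$, $L^\infty(0,T;L^1(\Omega))$, $L^\infty(0,T;H)$, respectively. For each $n$, let $\{U^n(t)\}_t$ be equi-integrable, and put $I^n(t)=\int_0^t\la A^n,v^n\ra$. Assume that
\begin{enumerate}
\item[(a)] $\pt v^n+A^n+\diver U^n=h^n$, $\sup_t|h^n|_*\to0$ and $v^n(0)\tow v_0$ in $H$;
\item[(b)] there are $\tilde v^n$, bounded in $L^\infty(0,T;H)$, and $\tilde A^n\in\M(\tilde v^n)$ with $\|\tilde v^n-v^n\|_X+\|\tilde A^n-A^n\|_{X^*}\to0$;
\item[(c)] $\E(v^n,U^n)+I^n\le E-m+o(1)$, uniformly for almost every $t$.
\end{enumerate}
Then there is a strict subsolution with datum $v_0$ and energy level $E$.
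\end{proposition}

\begin{proof}
Pass to a subsequence such that $\sup_t|v^n-\bar v|_*\to0$, such that $I^n\to I$ pointwise (Helly's theorem), and such that the measures $\nu^n=(\|v^n\|_{V_r}^r+\|A^n\|_{V_r^*}^{r'})\,dt$ converge weakly to a measure $\nu$. Here $\bar v$ is weakly continuous, $\bar v(0)=v_0$, and $I$ has bounded variation. By (b) and \eqref{coer}, $I(0_+)\ge0$.

Let $\delta\in(0,1/2)$, to be fixed at the end; the constants below do not depend on it. Put
\[
\mu(t)=\frac{\delta^2}T\int_0^tm^2,\qquad\lambda=1-\mu,\qquad\text{so that}\quad0<\mu\le\delta^2m^2\ \text{ on }(0,T].
\]

\smallskip\noindent\emph{Gluing.}
Choose $T=t_1>t_2>\dots\to0$ such that $t_2,t_3,\dots$ are not atoms of $\nu$. Choose $\e_j>0$ with
\begin{equation}\label{epsj}
\sum_{k\ge j}\frac{\e_k}{\mu(t_{k+1})}\le\mu(t_{j+1})\qquad\text{for all }j.
\end{equation}
Next choose $J_j=[t_{j+1},t_{j+1}+\tau_j]\subset[t_{j+1},t_j)$ with $\nu(J_j)<\e_j^{r'}$. Finally choose increasing indices $n_j$ such that, for all $n\ge n_j$,
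\[
\nu^n(J_j)\le\e_j^{r'},\qquad\nu^n([t_{j+1},t_j])\le\nu([t_{j+1},t_j])+\e_j,\qquad\sup_t|v^n-\bar v|_*\le\e_j\tau_j.
\]
We also require, for $n\ge n_j$, that the null sequences in (a), (b), (c) and the values of $|I^n-I|$ at $t_j$ and $t_{j+1}$ be at most $\e_j$. On $(t_{j+1},t_j]$, put $\chi=\min\{1,(t-t_{j+1})/\tau_j\}$ and
\[
(\hat v,\hat A,\hat U)=\chi\,(v^{n_j},A^{n_j},U^{n_j})+(1-\chi)(v^{n_{j+1}},A^{n_{j+1}},U^{n_{j+1}}).
\]
Then $\hat v\in C((0,T];H)$, $\hat v(t)\tow v_0$ as $t\to0_+$, and $\|\hat v\|_X+\|\hat A\|_{X^*}\le C$. Moreover,
\[
\pt\hat v+\hat A+\diver\hat U=\hat h,\qquad|\hat h|_*\le3\e_j\quad\text{on }(t_{j+1},t_j].
\]
The integral of $\la\hat A,\hat v\ra$ over $(t_{k+1},t_k)$ is $I(t_k)-I(t_{k+1})+O(\e_k)$. Summing over $k>j$ and using $I(0_+)\ge0$, we find
\[
\hat I(t):=\int_0^t\la\hat A,\hat v\ra\le I^{n_j}(t)+C\mu(t)\qquad\text{for }t\in(t_{j+1},t_j].
\]
On $J_j$ we have $|I^{n_j}-I^{n_{j+1}}|\le C\e_j$. So (c) and the convexity of $\E$ give
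\begin{equation}\label{hatE}
\E(\hat v,\hat U)+\hat I\le E-m+C\mu.
\end{equation}

\smallskip\noindent\emph{Restoring the graphs.}
By Lemma~\ref{mono}, there is a solution of
\[
\pt z+A=\lambda\hat A+\mu'\hat v-\lambda K\hat h,\qquad z(0)=0,\qquad A\in\M(v),\qquad v:=\lambda\hat v+z,
\]
with bounds independent of $\delta$. By \eqref{K}, we have $\pt v+A+\diver U=0$ for $U=\lambda(\hat U+DK\hat h)$. Thus $(v,A,U-v\otimes v)$ is a subsolution with datum $v_0$. Testing with $z$ and using \eqref{mix}, we get
\begin{equation}\label{zeq}
\frac d{dt}\frac12\|z\|^2=\mu\,\Theta_1+\mu\,\Theta_2+\mu'(\hat v,z),
\end{equation}
where
\[
\Theta_1=\lambda\la\hat A,\hat v\ra-\la A,v\ra,\qquad\mu\,\Theta_2=-\lambda\la A-\hat A,v-\hat v\ra-\lambda(K\hat h,z).
\]
Clearly $\int_0^T|\Theta_1|\le C$. On $(t_{j+1},t_j)$, the pair $(\hat v,\hat A)$ is within $C\e_j$ of $(\tilde v^{n_j},\tilde A^{n_j})$ in $X\times X^*$. By monotonicity, the integral of the positive part $\mu\,\Theta_2^+$ over this interval is at most $C\e_j$. Hence $\int_0^t\Theta_2^+\le C\mu(t)$ by \eqref{epsj}. Integrating \eqref{zeq}, we obtain
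\[
\frac{\|z(t)\|^2}{2\mu(t)}\le\int_0^t|\Theta_1|+C\mu(t)+C\sup_{(0,t)}\|z\|.
\]
So $\|z\|^2\le C\mu$, and $\|z\|^2/\mu\to0$ as $t\to0_+$. By \eqref{zeq} and Young's inequality,
\[
\frac d{dt}\frac{\|z\|^2}{2\mu}\le\Theta_1+\Theta_2^++\frac{\mu'}2\|\hat v\|^2.
\]
Therefore $\int_0^t\Theta_1\ge-C\mu(t)$, which gives $\int_0^t\la A,v\ra\le\hat I(t)+C\mu(t)$. Also $\|v-\hat v\|+\|U-\hat U\|_1\le C\sqrt\mu$. Together with \eqref{hatE}, this yields
\[
\E(v,U)+\int_0^t\la A,v\ra\le E-m+C\delta m.
\]
If $C\delta\le1/2$, the subsolution is strict.
\end{proof}

\subsection{Limit $\e\to0_+$}

\begin{proposition}\label{dich}
There are $t_0\in[0,T]$ and a weakly continuous solution $u$ of
\[
\pt u+A_u+\diver(u\otimes u)=0,\qquad A_u\in\M(u),\qquad u(0)=v_0
\]
on $[0,t_0]$ with the following properties. Its gap $g_u$ with respect to $\frac12\|v_0\|^2$ is nonnegative everywhere and zero almost everywhere on $[0,t_0]$. If $t_0<T$, there is a strict subsolution on $[t_0,T]$ with datum $u(t_0)$ and energy level
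\[
E=\frac12\|v_0\|^2-\int_0^{t_0}\la A_u,u\ra.
\]
\end{proposition}

\begin{proof}
Let $(u^n,A_u^n,U_u^n)$ be given by Proposition~\ref{approx} with $a=0$, $G=0$, $\kappa=1$, $z_0=v_0$ and $\e=1/n$. Then
\begin{equation}\label{base}
\frac d{dt}\frac12\|u^n\|^2+\la A_u^n,u^n\ra\le0.
\end{equation}
For a subsequence, $\sup_t|u^n-u|_*\to0$, $u^n\tow u$ in $X$, $A_u^n\tow A_u$ in $X^*$, and
\[
\|u^n\|^2-\|u\|^2\overset{*}{\tow}d\ge0\qquad\text{in }L^\infty(0,T).
\]

\smallskip\noindent\emph{Graphs identification.}
Let $t_*$ be the largest time with $\int_0^{t_*}d=0$. Then $u^n\to u$ in $L^2(0,t_*;H)$, and $U_u^n\to u\otimes u$ in $L^1((0,t_*)\times\Omega)$. The strong convergence on the boundary identifies $\B$, and Lemma~\ref{divcurl} identifies $\A$. So $u$ solves the problem on $[0,t_*]$. By \eqref{base} and \eqref{lsc}, we have $g_u\ge0$ on $[0,t_*]$, and $g_u(t)\ge g_u(s)$ for almost every $s$ and all $t\in[s,t_*]$.

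Let $t_0\le t_*$ be the largest time with $\int_0^{t_0}g_u=0$, and assume $t_0<T$. It remains to verify the hypotheses of Proposition~\ref{glue} on $[t_0,T]$.

\smallskip\noindent\emph{The case $t_0<t_*$.}
Fix $t_1\in(t_0,t_*)$. Let $m(t)$ be the minimum of $1$ and the essential infimum of $g_u$ over $(\min\{t,t_1\},t_*)$. It is nondecreasing, and positive for $t>t_0$. For $t\in[t_0,t_1]$, let $(v^n,A^n,U^n)(t)$ be the mean value of $(u,A_u,u\otimes u)$ over $(t,t+1/n)$. These mean values satisfy (a) with $h^n=0$, and (b) with $(\tilde v^n,\tilde A^n)=(u,A_u)$. By the convexity of $\E$,
\[
\E(v^n,U^n)(t)\le n\int_t^{t+1/n}\frac12\|u\|^2\le E-m(t)-\int_{t_0}^t\la A^n,v^n\ra+o(1)
\]
uniformly on $[t_0,t_1]$, which is (c). On $[t_1,T]$ we continue from $v^n(t_1)$ by Proposition~\ref{approx}, with $a=0$, $G=0$, $\kappa=1$ and $\e=1/n$. The analogue of \eqref{base} preserves (c), and (b) is trivial there.

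\smallskip\noindent\emph{The case $t_0=t_*$.}
Put $\mu=\frac12+\frac{t-t_0}{4T}$ and $\lambda=1-\mu$. By Proposition~\ref{approx} with $\e=1/n$, we can solve
\[
\pt z^n+A^n+\mu^{-1}\diver U_z^n=\lambda A_u^n+\mu'u,\qquad A^n\in\M(v^n),\qquad v^n:=\lambda u^n+z^n,
\]
on $[t_0,T]$ with $z^n(t_0)=\mu(t_0)u^n(t_0)$, and the bounds are uniform in $n$. Then $v^n(t_0)=u^n(t_0)$ and
\[
\pt v^n+A^n+\diver U^n=\mu'(u-u^n),\qquad U^n:=\lambda U_u^n+\mu^{-1}U_z^n.
\]
Thus (a) and (b) hold. The field $v^n$ is a convex combination of $u^n$ and $z^n/\mu$, so
\[
\E(v^n,U^n)\le\frac\lambda2\|u^n\|^2+\frac1{2\mu}\|z^n\|^2+\frac Cn.
\]
We test the equation for $z^n$ with $z^n$, and use \eqref{mix}, monotonicity and Young's inequality. This gives the first of the following inequalities, and \eqref{base} gives the second:
\begin{align*}
\frac d{dt}\frac{\|z^n\|^2}{2\mu}&\le\lambda\la A_u^n,u^n\ra-\la A^n,v^n\ra+\frac{\mu'}2\|u\|^2,\\
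\frac d{dt}\frac{\lambda\|u^n\|^2}2&\le-\lambda\la A_u^n,u^n\ra-\frac{\mu'}2\|u^n\|^2.
\end{align*}
Adding and integrating, we arrive at
\[
\E(v^n,U^n)(t)+\int_{t_0}^t\la A^n,v^n\ra\le\frac12\|u^n(t_0)\|^2-\frac1{8T}\int_{t_0}^t\big(\|u^n\|^2-\|u\|^2\big)+\frac Cn.
\]
By \eqref{base} and \eqref{lsc}, $\limsup\frac12\|u^n(t_0)\|^2\le E$. Hence (c) holds with $m(t)=\min\{1,\frac1{8T}\int_{t_0}^td\}$, which is positive for $t>t_0=t_*$.
\end{proof}

\subsection{Perturbation of subsolutions}

\begin{proposition}\label{pert}
Let $(v,A,R)$ be a subsolution with gap $g\ge-1$. Let $s\in(0,T)$, $\gamma\in(0,1)$ and $M>0$, and let $\mathcal O$ be a weakly open neighbourhood of $A$ in $X^*$. Let $\theta,\rho\in C([0,T])$ vanish on $[0,s]$ and satisfy
\[
0\le\theta\le1,\qquad\theta[R]\le\rho\le\tfrac12M^2.
\]
If $r<6/5$, there is a subsolution $(v',A',R')$ with gap $g'$, equal to $(v,A,R)$ for $t<s$, such that $A'\in\mathcal O$ and
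\begin{gather}
[R']\le(1-\theta)[R]+\gamma M^2,\label{p1}\\
\tfrac12\|v'-v\|^2\le\rho+\gamma M^2,\qquad\int_0^T\big(\rho-\tfrac12\|v'-v\|^2\big)\le\gamma M^2T,\label{p2}\\
\big|g'-g+\tfrac12\|v'-v\|^2\big|\le\gamma M^2.\label{p3}
\end{gather}
If $r=6/5$ and $M\le1/C_\gamma$, the same holds with $C_\gamma M^{1/5}$ added to the right-hand side of \eqref{p3}. Here $C_\gamma$ depends only on $\gamma$, $E$ and the data.
\end{proposition}

\begin{proof}
It suffices to obtain the estimates with $C\gamma$ in place of $\gamma$. We write $O(\gamma M^2)$ for tensors whose $L^1(\Omega)$-norm is at most $C\gamma M^2$, uniformly in time.

\smallskip\noindent\emph{Reduction to a step function.}
The tensor
\[
P^0=\theta\big(R-\lambda_{\min}(R)\Id\big)+\frac{2(\rho-\theta[R])}{3|\Omega|}\,\Id
\]
is positive semidefinite, differs from $\theta R$ by a multiple of $\Id$, and satisfies $\io\tr P^0=2\rho$. Set it to zero where it is large and near $\partial\Omega$. By equi-integrability, this gives a bounded tensor $P^\flat=P^0+O(\gamma M^2)$.

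Let $P_j$ be the mean values of $P^\flat$ over the cells of a product grid in $(s,T)\times\R^3$ whose mesh tends to zero. Then $P_j\to P^\flat$ in $L^{r'}(Q)$. Apply Lemma~\ref{corr} with $w_j=0$ and $k_j=\diver(P^\flat-P_j)$. For large $j$ we obtain a subsolution with $A_j\in\mathcal O$, whose velocity and gap are as close as we wish to $v$ and $g$, uniformly in time. Up to a multiple of $\Id$, its stress is
\[
(1-\theta)R+P+O(\gamma M^2),\qquad P:=P_j.
\]
We call this subsolution $(v,A,R)$ again. It remains to remove $P$ from its stress.

The step function $P$ is positive semidefinite and compactly supported in $\Omega$. For large $j$, the function $b^2(t)=\io\tr P$ satisfies
\[
b\le M,\qquad|b^2-2\rho|\le C\gamma M^2.
\]
On each time cell of the grid, $b$ is constant and $P$ is a finite sum $\sum_kp_k(x)\,\xi_k\otimes\xi_k$, with step functions $p_k\ge0$ and unit vectors $\xi_k$. Fix $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$ and $\int\chi^2\ge1-\gamma$. Fix $L>0$ so small that the $3L$-neighbourhood of the spatial support of $P$ lies in $\Omega$, and
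\[
P_L:=\sum_k\xi_k\otimes\xi_k\int_0^1\chi^2(\tau)\,p_k(x-\tau L\xi_k)\,d\tau=P+O(\gamma M^2).
\]
Note that $\diver P_L=L^{-1}\sum_k\xi_k\int_0^1(\chi^2)'(\tau)\,p_k(x-\tau L\xi_k)\,d\tau$ is a bounded function.

\smallskip\noindent\emph{The profile.}
Take $\vartheta_0\in C_c^\infty(\R^3)$ with $\|\partial_1^2\vartheta_0\|_{L^2}=1$, and put $\vartheta(x)=\kappa^{1/2}\vartheta_0(x_1,x_2,\kappa x_3)$. Define
\begin{gather*}
\phi=\partial_1^2\vartheta,\qquad W=(-\partial_1\partial_3\vartheta,\,0,\,\phi),\\
Z=\partial_1\partial_3\vartheta\,(e_1\otimes e_3+e_3\otimes e_1)-2\partial_3^2\vartheta\,e_1\otimes e_1.
\end{gather*}
Then $\diver W=0$, $\int W=0$, $\partial_3W=\diver Z$ and $\|\phi\|_{L^2}=1$. We fix $\kappa=\kappa(\gamma)$ so small that
\begin{equation}\label{profile}
\|W-\phi e_3\|_{L^2}+\|\phi^2\|_{L^2}+\|Z\|_{L^1}\le C\kappa^{1/2}\le\gamma.
\end{equation}

\smallskip\noindent\emph{The moving jet.}
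Let $\ell>0$ be small and put $c_\ell=M\ell^{-3/2}$. Consider a time cell on which $b>0$. Choose a sequence $(x_i,\xi^i)$ in the support of the probability measure $\pi=b^{-2}\sum_kp_k\,dx\otimes\delta_{\xi_k}$ which is equidistributed with respect to $\pi$. Such a sequence exists by the law of large numbers. Divide the cell into consecutive intervals $[s_i,s_i+L/c_\ell]$, leaving out a shorter remainder. On the $i$-th interval, put $\xi=\xi^i$ and
\[
a(t)=b\,\chi\big(c_\ell(t-s_i)/L\big),\qquad y=\ell^{-1}\big(x-x_i-c_\ell(t-s_i)\xi\big).
\]
At all other times put $a=0$. After rotating the profile so that $e_3$ becomes $\xi$, define
\[
W_\ell=\ell^{-3/2}W(y),\qquad\phi_\ell=\ell^{-3/2}\phi(y),\qquad Z_\ell=\ell^{-3}Z(y),\qquad\Phi=c_\ell^{-1}a^2\phi_\ell^2\,\xi.
\]
Direct differentiation gives
\begin{equation}\label{jet}
\begin{aligned}
\pt(aW_\ell)&=a'W_\ell-\diver(aMZ_\ell),\\
\pt\Phi&=c_\ell^{-1}(a^2)'\phi_\ell^2\,\xi-\diver(a^2\phi_\ell^2\,\xi\otimes\xi).
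\end{aligned}
\end{equation}
Fix $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$, equal to $1$ on the $2L$-neighbourhood of the spatial support of $P$. With $\Psi=(-\Delta)^{-1}\curl\Phi$ and $q=(-\Delta)^{-1}\diver\Phi$ computed in $\R^3$, put
\[
w=aW_\ell+\curl(\zeta\Psi)=aW_\ell+\Phi+\nabla(\zeta q)+\mathcal K\Phi,\qquad\mathcal K\Phi:=\nabla\zeta\times\Psi-q\nabla\zeta.
\]
The field $w$ is smooth, solenoidal and compactly supported in $(s,T)\times\Omega$.

The supports of $\Phi$ and $\nabla\zeta$ are separated. Hence $\mathcal K$ acts through a smooth kernel, and all terms containing derivatives of $\zeta$ are bounded by a multiple of $\|\Phi\|_1\le M\ell^{3/2}$ in every $C^k$-norm. The field $\curl\Psi$ is the Helmholtz projection of $\Phi$ in $\R^3$, and this projection is bounded on $L^p$ and commutes with derivatives. By \eqref{profile} and scaling we obtain, uniformly in time as $\ell\to0$,
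\begin{equation}\label{west}
\begin{aligned}
\|w-a\phi_\ell\xi\|_2&\le2\gamma M+o(1),\\
\|\nabla w\|_p&\le C_{\gamma,p}\,M\ell^{3/p-5/2}+o(1)\qquad(1<p\le6/5).
\end{aligned}
\end{equation}
In particular, $\sup_t\|\nabla w\|_1\to0$ and $|\|w\|^2-a^2|\le C\gamma M^2$. Since $a\le b$ and $\int_0^Ta^2\to\int_0^1\chi^2\int_0^Tb^2$, the field $w$ satisfies the bounds required of $v'-v$ in \eqref{p2}.

\smallskip\noindent\emph{The new stress.}
By \eqref{jet}, as functionals on $\V$,
\[
\pt w+\diver(w\otimes w-P_L-Y)=h_\ell,
\]
where $Y=w\otimes w-a^2\phi_\ell^2\,\xi\otimes\xi-aMZ_\ell=O(\gamma M^2)$ and
\[
h_\ell=a'W_\ell+\mathcal K\pt\Phi+\big(c_\ell^{-1}(a^2)'\phi_\ell^2\,\xi-\diver P_L\big).
\]
We claim that $h_\ell$ is bounded in $L^\infty(0,T;L^1(\Omega))$ and tends to zero in distributions.

The first term is bounded because $|a'|\le Cc_\ell$ and $\|W_\ell\|_1=C\ell^{3/2}$, with constants independent of $\ell$. It has mean zero and support of diameter $O(\ell)$, so it tends to zero. The second term is bounded by \eqref{jet}, and it is the time derivative of $\mathcal K\Phi\to0$. The third term is clearly bounded. For $\varphi\in C_c^\infty(\Omega)$, the mean value of $\io c_\ell^{-1}(a^2)'\phi_\ell^2\,\xi\cdot\varphi$ over the $i$-th interval is $\psi(x_i,\xi^i)+O(\ell)$, where
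\[
\psi(x,\xi)=\frac{b^2}L\int_0^1(\chi^2)'(\tau)\,\xi\cdot\varphi(x+\tau L\xi)\,d\tau,\qquad\int\psi\,d\pi=\io\diver P_L\cdot\varphi.
\]
Equidistribution now proves the claim.

The spatial supports of $h_\ell$ lie in a fixed compact subset of $\Omega$. Let $\eta_\delta$ be a radial mollifier at scale $\delta$, and let $\mathcal G_\delta$ be the decaying solution of $\Delta\mathcal G_\delta=\delta_0-\eta_\delta$. By Newton's theorem it is supported in the ball of radius $\delta$, and $\|\nabla\mathcal G_\delta\|_{L^1}\le C\delta$. Since $2\diver D=\Delta+\nabla\diver$, we have on $\V$
\[
h_\ell=\diver Y'+\eta_\delta*h_\ell,\qquad Y'=2D(\mathcal G_\delta*h_\ell).
\]
Fix $\delta$ so small that $Y'=O(\gamma M^2)$ for all $\ell$. Then $k_\ell=-\eta_\delta*h_\ell$ tends to zero weakly$^*$ in $L^\infty(Q)$.

Apply Lemma~\ref{corr} to $w$ and $k_\ell$ as $\ell\to0$. By \eqref{west}, $\omega=0$ if $r<6/5$, and $\omega\le C_\gamma M$ if $r=6/5$. We obtain $z$, $N$ and $A'$. Adding the equations for $v$, $w$ and $z$, we see that $v'=v+w+z$ is a subsolution with stress
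\[
R'=R-P_L-Y-Y'+N+(v\otimes v+w\otimes w-v'\otimes v').
\]
Equi-integrability is preserved, because for fixed $\ell$ each added term is either bounded or continuous in $L^1(\Omega)$.

The set $v([s,T])$ is compact in $H$, while $w$ is bounded in $L^2(\Omega)$ and tends to zero in $L^1(\Omega)$, uniformly in time. Hence $\sup_t\|v\otimes w\|_1\to0$. Together with $\sup_t\|z\|\to0$, this shows that the last bracket in $R'$ tends to zero in $L^1(\Omega)$ and that $(v,v'-v)\to0$, both uniformly in time. For small $\ell$ we obtain $A'\in\mathcal O$, \eqref{p1} and \eqref{p2}. Finally,
\[
g'-g+\tfrac12\|v'-v\|^2=-(v,v'-v)-\int_0^t\big(\la A',v'\ra-\la A,v\ra\big).
\]
So \eqref{p3} follows from \eqref{corrd}, where $C_v$ is controlled by the lower bound on the gap.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We construct subsolutions $(v_n,A_n,R_n)$ with gaps $g_n$ by repeated use of Proposition~\ref{pert}. In each step, $\theta$ is a continuous function with values in $[0,1]$ which vanishes on $[0,s]$ and equals $1$ on $[2s,T]$. The neighbourhood $\mathcal O$ is chosen so that
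\begin{equation}\label{weakclose}
\Big|\int_0^T\la A_{n+1}-A_n,v_j\ra\Big|\le2^{-n}\qquad\text{for }j\le n.
\end{equation}

\subsubsection*{Iteration for $r<6/5$}
If $t_0=T$ in Proposition~\ref{dich}, no iteration is needed. Otherwise we shift $t_0$ to $0$ and start from the strict subsolution found there.

Let the $n$-th subsolution be strict. Then $g_n$ is bounded, and it is continuous and positive on $(0,T]$. Choose $s$ with $\int_0^{2s}g_n\le4^{-n-2}$. Choose $\delta>0$ with $T\delta\le4^{-n-2}$ and $g_n-[R_n]\ge2\delta$ on $(s,T)$. Apply Proposition~\ref{pert} with $\rho=\theta(g_n-\delta)$, with $M^2\ge2\sup\rho$ and with $\gamma M^2\le\delta/4$. On $(s,T)$, the estimates \eqref{p1}--\eqref{p3} give
\[
g_{n+1}-[R_{n+1}]\ge(1-\theta)(g_n-[R_n])+\theta\delta-\tfrac34\delta\ge\tfrac14\delta.
\]
So the new subsolution is strict. They also give
\[
\int_0^Tg_{n+1}\le\int_0^T(g_n-\rho)+\tfrac12T\delta\le4^{-n-1},\qquad\frac12\int_0^T\|v_{n+1}-v_n\|^2\le\int_0^Tg_n+T\delta.
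\]
Thus $v_n$ converges in $L^2(0,T;H)$. Since $0\le[R_n]\le g_n$, both $g_n$ and $[R_n]$ tend to zero in $L^1(0,T)$.

\subsubsection*{Iteration for $r=6/5$}
Let $\e\in(0,1)$, $E=\frac12\|v_0\|^2$, $\gamma=1/16$ and $M_n=2^{-n}M_0$. Take $M_0\le1/C_\gamma$ so small that
\[
\sum_{n\ge1}\big(2M_n^2+C_\gamma M_n^{1/5}\big)\le\e/2.
\]
To start, choose $y_j\in\V$ with $y_j\to v_0$ in $H$. Choose $\tau_j\downarrow0$ so rapidly that the tensor $U$, equal to $y_j\otimes y_j$ on $(\tau_{j+1},\tau_j]$, satisfies $\diver U\in L^{r'}(0,\tau_1;H)$. Solve $\pt v+A+\diver U=0$, $v(0)=v_0$, by Lemma~\ref{mono}. Since $v$ is continuous in $H$, both the gap and $\|U-v\otimes v\|_1$ tend to zero as $t\to0_+$. We stop at a sufficiently small time and continue by Proposition~\ref{approx}, with a sufficiently small error. This gives a subsolution with $g_1\ge-\e/2$ which satisfies, for $n=1$,
\begin{equation}\label{ind}
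v_n\in C([0,T];H),\qquad[R_n]\le\tfrac12M_n^2,\qquad[R_n(t)]\to0\ \text{ as }t\to0_+.
\end{equation}
Given \eqref{ind}, choose $s$ with $[R_n]\le M_n^2/16$ on $(0,2s)$. Apply Proposition~\ref{pert} with $M=M_n$ and $\rho=\frac12\theta M_n^2$. Then \eqref{ind} holds for $n+1$, and
\[
\sup_t\|v_{n+1}-v_n\|^2\le2M_n^2,\qquad g_{n+1}\ge g_n-2M_n^2-C_\gamma M_n^{1/5}.
\]
Hence $g_n\ge-\e$ for all $n$, the sequence $v_n$ converges in $C([0,T];H)$, and $[R_n]\to0$ uniformly.

\subsubsection*{Limit passage and graphs identification}
In both cases the gaps are bounded below, so $v_n$ is bounded in $X\cap L^\infty(0,T;H)$ and $A_n$ is bounded in $X^*$. Let $v$ be the limit of $v_n$, and let $A$ be a weak limit point of $A_n$. Then $v_n\otimes v_n\to v\otimes v$ in $L^1(Q)$, and the trace-free part of $R_n$ tends to zero in $L^1(Q)$. Therefore
\[
\pt v+A+\diver(v\otimes v)=0.
\]
The equations also show that $v$ is weakly continuous and that $v_n(t)\tow v(t)$ for every $t$. In particular, $v$ has the prescribed datum.

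Summing \eqref{weakclose} over $n\ge j$ gives $|\int_0^T\la A-A_j,v_j\ra|\le2^{1-j}$. Since $v_j\tow v$ in $X$, it follows that
\[
\int_0^T\la A_j,v_j\ra\to\int_0^T\la A,v\ra.
\]
Thus $A\in\M(v)$, which means that both constitutive relations hold. The bound $\sigma\in L^\infty(0,T;L^2(\partial\Omega))$ follows from $|\sigma|\le C(1+|v|)$.

\subsubsection*{Energy inequality}
We work along the subsequence with $A_n\tow A$. Applying \eqref{lsc} on $(0,t)$ and on $(t,T)$, we get $\int_0^t\la A_n,v_n\ra\to\int_0^t\la A,v\ra$ for every $t$. Hence the gap $g$ of $v$ satisfies $g(t)\ge\limsup g_n(t)$ for every $t$, and $g_n\to g$ in measure.

For $r=6/5$ this gives $g\ge-\e$ and proves (ii). For $r<6/5$ it gives $g(t)\ge0$ for all $t>0$, and $g=0$ almost everywhere. We undo the shift in time and concatenate $v$ with the solution $u$ on $[0,t_0]$. By the choice of $E$ in Proposition~\ref{dich}, the result satisfies \eqref{energy} with $\e=0$ at all times, and with equality at almost all times.

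\subsubsection*{Initial data attainment}
For $r<6/5$, the energy inequality yields $\limsup_{t\to0_+}\|v(t)\|\le\|v_0\|$. Together with weak continuity, this gives $v(t)\to v_0$ in $H$. For $r=6/5$, the solution is continuous in $H$. \qed

\appendix

\section{A parabolic div-curl lemma}\label{app}

The truncation result of \cite{BDS} requires convergence of the convective term in $L^{1+\e}$. Only $L^1$ is available here, so we argue directly.

\begin{lemma}\label{divcurl}
Let $u^n$ be solenoidal, with $u^n\to u$ in $L^2(Q)$ and $u^n\tow u$ in $L^r(0,T;W^{1,r}(\Omega))$. Let $(S^n,Du^n)\in\A$, $S^n\tow S$ in $L^{r'}(Q)$ and $G^n\to0$ in $L^1(Q)$. If
\[
\pt\curl(u^n-u)=\curl\diver(S^n-S+G^n)
\]
in the sense of distributions in $Q$, then $(S,Du)\in\A$ almost everywhere.
\end{lemma}

\begin{proof}
Along a subsequence there are sets $B_n\subset Q$ with $|B_n|\to0$ such that, with $S_e^n=S^n1_{Q\setminus B_n}$, the functions $|S_e^n|^{r'}$ are equi-integrable; see \cite{FMP}. Since $S^n-S_e^n\to0$ in $L^1(Q)$, we may replace $S^n$ by $S_e^n$ in the equation, at the cost of changing $G^n$.

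Fix $\psi\in C_c^\infty(Q)$, and regard $\Omega$ as a subset of a large flat torus $\mathbb T^3$. On $(0,T)\times\mathbb T^3$ put
\[
d^n=u^n-u,\qquad a^n=\psi(S_e^n-S),\qquad\omega^n=\psi\curl d^n,\qquad b^n=\curl\diver\Delta^{-1}a^n.
\]
The sequence $\omega^n$ is bounded in $L^r$. We have $\curl(\psi d^n)-\omega^n\to0$ and $\diver(\psi d^n)\to0$ in $L^2$. The Helmholtz decomposition of $\psi d^n$ therefore gives
\begin{equation}\label{pair}
\int\psi^2(S_e^n-S):Dd^n=\int b^n\cdot\omega^n+o(1).
\end{equation}
Localizing the equation, we get
\begin{equation}\label{vort}
\pt\omega^n=\Delta b^n+\curl\diver(\psi G^n)+p_0^n+\sum_{i=1}^3\partial_ip_i^n,
\end{equation}
where the $p_i^n$ are supported in $\operatorname{supp}\psi$, bounded in $L^1$, and tend to zero in distributions.

For $\delta>0$, let $\mathcal H_\delta$ be the solution operator of $\pt-\delta\Delta$ with zero initial value, and put $\mathcal P_\delta=-\delta\Delta\mathcal H_\delta$. By parabolic Calder\'on--Zygmund theory \cite{FR}, the operator $\nabla^2\mathcal H_\delta$ is of weak type $(1,1)$, and $\mathcal P_\delta$ is bounded on $L^p$ for $1<p<\infty$. The latter bound is uniform in $\delta$, as one sees by rescaling time. The operators $\mathcal H_\delta$ and $\nabla\mathcal H_\delta$ have integrable convolution kernels, so they map $p_i^n$ to null sequences in $L^1$. The adjoint operators, which correspond to the backward heat equation, have the same properties. Applying $\mathcal H_\delta$ and $\mathcal H_\delta^*$ to \eqref{vort}, we find that for fixed $\delta$
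\begin{equation}\label{two}
e^n:=\omega^n-\mathcal P_\delta\omega^n+\delta^{-1}\mathcal P_\delta b^n\to0,\qquad\mathcal P_\delta^*b^n-\delta(\omega^n-\mathcal P_\delta^*\omega^n)\to0
\end{equation}
in measure. Both sequences are bounded in $L^r$.

We can split $a^n$ into a uniformly bounded part and a part that is uniformly small in $L^{r'}$. The $L^p$-bounds then show that $|b^n|^{r'}$ and $|\mathcal P_\delta^*b^n|^{r'}$ are equi-integrable, uniformly in $n$ and $\delta$. Hence $\int b^n\cdot e^n\to0$. The second relation in \eqref{two} gives $\limsup_n\|\mathcal P_\delta^*b^n\|_{L^1}\le C\delta$, and consequently
\[
\lim_{\delta\to0}\,\limsup_{n\to\infty}\|\mathcal P_\delta^*b^n\|_{L^{r'}}=0.
\]
The energy identity for the heat equation gives $\int b^n\cdot\mathcal P_\delta b^n\ge0$. Therefore
\[
\int b^n\cdot\omega^n=\int b^n\cdot e^n+\int\mathcal P_\delta^*b^n\cdot\omega^n-\frac1\delta\int b^n\cdot\mathcal P_\delta b^n\le o(1)+C\|\mathcal P_\delta^*b^n\|_{L^{r'}}.
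\]
Letting $n\to\infty$ and then $\delta\to0$, we conclude from \eqref{pair} that
\[
\limsup_{n\to\infty}\int\psi^2S_e^n:Du^n\le\int\psi^2S:Du.
\]
The pairs $(S_e^n,1_{Q\setminus B_n}Du^n)$ belong to $\A$ and converge weakly to $(S,Du)$. By Minty's lemma, $(S,Du)\in\A$ almost everywhere on $\{\psi\ne0\}$. Since $\psi$ was arbitrary, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABM} A.~Abbatiello, M.~Bul\'i\v cek, and E.~Maringov\'a, \emph{On the dynamic slip boundary condition for Navier--Stokes-like problems}, arXiv:2009.09057 (2020).

\bibitem{AF} A.~Abbatiello and E.~Feireisl, \emph{On a class of generalized solutions to equations describing incompressible viscous fluids}, Ann. Mat. Pura Appl. \textbf{199} (2020), 1183--1195.

\bibitem{BDS} D.~Breit, L.~Diening, and S.~Schwarzacher, \emph{Solenoidal Lipschitz truncation for parabolic PDEs}, Math. Models Methods Appl. Sci. \textbf{23} (2013), 2671--2700.

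\bibitem{BCK} E.~Bru\`e, M.~Colombo, and A.~Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934 (2024).

\bibitem{BCV} T.~Buckmaster, M.~Colombo, and V.~Vicol, \emph{Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1}, J. Eur. Math. Soc. \textbf{24} (2022), 3333--3378.

\bibitem{BV} T.~Buckmaster and V.~Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. \textbf{189} (2019), 101--144.

\bibitem{BGMS} M.~Bul\'i\v cek, P.~Gwiazda, J.~M\'alek, and A.~\'Swierczewska-Gwiazda, \emph{On unsteady flows of implicitly constituted incompressible fluids}, SIAM J. Math. Anal. \textbf{44} (2012), 2756--2801.

\bibitem{BMS} J.~Burczak, S.~Modena, and L.~Sz\'ekelyhidi, Jr., \emph{Non uniqueness of power-law flows}, Comm. Math. Phys. \textbf{388} (2021), 199--243.

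\bibitem{CDM} S.~Conti, G.~Dolzmann, and S.~M\"uller, \emph{The div-curl lemma for sequences whose divergence and curl are compact in $W^{-1,1}$}, arXiv:0907.0397 (2009).

\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi, Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{195} (2010), 225--260.

\bibitem{DW} J.~Demmel and E.~Wiedemann, \emph{Global existence of admissible weak solutions for the incompressible Euler equations}, arXiv:2612.15427 (2026).

\bibitem{DRW} L.~Diening, M.~R\r{u}\v zi\v cka, and J.~Wolf, \emph{Existence of weak solutions for unsteady motions of generalized Newtonian fluids}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{9} (2010), 1--46.

\bibitem{FR} E.~B. Fabes and N.~M. Rivi\`ere, \emph{Singular integrals with mixed homogeneity}, Studia Math. \textbf{27} (1966), 19--38.

\bibitem{FMP} I.~Fonseca, S.~M\"uller, and P.~Pedregal, \emph{Analysis of concentration and oscillation effects generated by gradients}, SIAM J. Math. Anal. \textbf{29} (1998), 736--756.

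\bibitem{Lady} O.~A. Ladyzhenskaya, \emph{The mathematical theory of viscous incompressible flow}, Gordon and Breach, New York, 1969.

\bibitem{Z} E.~Zeidler, \emph{Nonlinear functional analysis and its applications II/B}, Springer, New York, 1990.

\end{thebibliography}

\end{document}
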